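\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\p}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\linspan}{span}

\title{Inverse obstacle problem in the plane with finitely many sources and receivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a sound-soft obstacle in the plane from finitely many echoes. An echo is
the far field for one incident direction and one observation direction, as a function of the
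frequency. We prove that two echoes determine every smooth connected obstacle if the angle between
their momentum transfers is an irrational multiple of $\pi$. No convexity, analyticity or symmetry
is assumed. One echo never suffices, the condition on the angle is necessary, and we characterize
all sets of non-forward source--receiver pairs that give uniqueness. Obstacles with at most $N$
components are also determined by finitely many echoes, whose number depends only on $N$. Finally, a
single backscattering echo determines a generic connected obstacle up to congruence.
\end{abstract}

\section{Introduction and main results}

We identify $\R^2$ with $\C$, write $x\cdot y=\Re(x\bar y)$, and denote the unit circle by $S^1$. An
\emph{obstacle} is a nonempty finite union $\OO$ of pairwise disjoint closed Jordan domains with
$C^\infty$ boundaries. Its exterior is $\Omega:=\C\setminus\OO$.

For $k>0$ and $\omega\in S^1$, let $u=e^{ik\omega\cdot x}+u^s$ solve
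\[
(\Delta+k^2)u=0\quad\text{in }\Omega,\qquad u|_{\p\OO}=0,
\]
where $u^s$ satisfies the Sommerfeld radiation condition. The far field is defined by
\[
u^s(r\theta)=r^{-1/2}e^{ikr}\big(u^\infty(k,\theta,\omega)+o(1)\big),
\qquad r\to\infty,\quad\theta\in S^1 .
\]
For a fixed pair $(\theta,\omega)$ with $\theta\ne\omega$, we call the function
$k\mapsto u^\infty(k,\theta,\omega)$ the \emph{echo} of $\OO$ at $(\theta,\omega)$. It is real
analytic, so it is enough to measure it on an arbitrary interval of frequencies. The line
$\R(\omega-\theta)$ is called the \emph{axis} of the pair.

It is classical that the echoes for one $\omega$ and all $\theta\in S^1$ determine $\OO$, see
\cite[Section 5.1]{CK} and \cite{CS}. A radar or a sonar can sweep a band of frequencies, but it has
only a few transmitters and receivers. This leads to the question whether finitely many echoes
determine an obstacle. Linearized models suggest that they do not. In such models an echo carries
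only the projection of the scatterer onto the axis, and finitely many projections do not determine a
non-convex set \cite{Ga}.

We show that for the exact equation in the plane the answer is positive. Let $\PP$ be a nonempty set
of pairs $(\theta,\omega)\in S^1\times S^1$ with $\theta\neq\omega$. We say that $\PP$ is
\emph{dihedral} if, for some integer $d\ge1$, the angle between any two of its axes is a multiple of
$\pi/d$.

\begin{theorem}\label{thm:connected}
Suppose that $\PP$ is not dihedral. If two connected obstacles have the same echo at each pair in
$\PP$, then they coincide. If $\PP$ is dihedral, then there are two different connected obstacles
having the same echo at each pair in $\PP$.
\end{theorem}

In particular, two echoes determine all connected obstacles exactly when the angle between the two
axes is not in $\pi\mathbb Q$. One can use backscattering, $\theta=-\omega$, in two directions whose
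quotient is not a root of unity. One can also use a single source and two receivers whose quotient
is not a root of unity.

\begin{theorem}\label{thm:several}
Let $N\ge1$, and let $\Gamma_1,\Gamma_2\subset S^1$ be disjoint sets of $45N^2$ points each. Suppose
that $\PP$ contains $\Gamma_1\times\Gamma_2$ and is not dihedral. If two obstacles, each with at
most $N$ components, have the same echo at each pair in $\PP$, then they coincide.
\end{theorem}

The obstruction in Theorem \ref{thm:connected} is a consequence of reciprocity. It is described in
the following lemma, whose short proof is in the appendix.

\begin{lemma}\label{lem:mirror}
The echo at $(\theta,\omega)$ does not change when the obstacle is reflected in the axis of the
pair, or translated orthogonally to that axis.
\end{lemma}

Generically, a backscattering echo has no other ambiguities. For a connected obstacle, let
\begin{equation}\label{eq:psi}
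\psi(w)=\gamma\,(w+a_0+a_1w^{-1}+a_2w^{-2}+\cdots),\qquad\gamma>0,
\end{equation}
be the conformal map from $\{|w|>1\}$ onto $\Omega$.

\begin{theorem}\label{thm:one}
There is a countable family of nonzero real polynomials, each depending on finitely many of the
variables $\Re a_l,\Im a_l$, $l\geq1$, with the following property. Let $\OO$ be a connected
obstacle for which none of them vanishes. Then any connected obstacle having the same echo as $\OO$
at $(\theta,\omega)=(-1,1)$ is a vertical translate of $\OO$ or of its mirror image in the real
axis.
\end{theorem}

The maps (\ref{eq:psi}), with the $C^\infty$ topology on $S^1$, form an open subset of a Fr\'echet
space. Each polynomial is nonzero on an open dense set, so Theorem \ref{thm:one} applies to a dense
$G_\delta$ set of obstacles. We do not know whether it holds for all connected obstacles. All three
theorems concern sound-soft obstacles in the plane, and we make no claim about stability.

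The proofs start from an idea of Lassas and Oksanen \cite{LO}, who studied the wave equation on a
compact manifold with sources and observations on disjoint open sets. They continue the data
meromorphically in the frequency and obtain, as residues, the blocks of the spectral projections
that connect the sources to the receivers. Here the two sets shrink to points, and the exterior
Laplacian has no eigenvalues. However, each turn of $k$ around the origin changes $\log k$ and leaves
$k$ fixed. This makes $\log k$ an independent variable. The residues in this variable are the
kernels of the spectral projections of a compact operator on $L^2(S^1)$, evaluated at
$(\theta,\omega)$. As $k\to0$, the eigenvalues of this operator separate into groups of size
$k^{2j}$, and we show that the $j$th group detects the coefficients $a_{2j-1}$ and $a_{2j}$.

We next describe earlier work. The closest result that we know is due to Christiansen \cite{Ch}, who
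considered backscattering and generalized backscattering data in one or two directions. That work
uses high frequency asymptotics. These see the boundary only at the reflection points, so global
conclusions rest on analyticity of the boundary. Backscattering in all directions determines convex
obstacles by the asymptotics of Majda \cite{Ma}. See \cite{KR,HKS} for related results, and
\cite{LL} for a recent near field theorem, also for convex obstacles. We are not aware of an earlier
uniqueness theorem with finitely many echoes for general smooth obstacles.

Several of our tools have been used before. The relation between the scattering matrices on
different sheets of the logarithmic cover is studied by Christiansen and Hislop \cite{CH}. Colton
and Kleinman \cite{CKl} related the coefficients in (\ref{eq:psi}) to the low frequency behaviour of
the Fourier coefficients of the far field, which requires all observation directions. Faber
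polynomials are used to compute polarization tensors in \cite{CKL}. The use of the function field of
the double in planar potential theory is developed by Bell \cite{Bel}. Dihedral systems of lines
also appear in the characterization of injectivity sets for the circular Radon transform by
Agranovsky and Quinto \cite{AQ}.

\section{Spectral analysis of an echo}

From now on $\OO$ and $\tilde\OO$ are two obstacles, and a tilde marks the objects associated with
$\tilde\OO$. Fix $R$ larger than both diameters. By the series expansion of the Hankel function,
\[
\tfrac i4H_0^{(1)}(k|x|)=\Psi_k(x)+\ell(k)J_0(k|x|),\qquad
\ell(k):=\frac i4-\frac1{2\pi}\Big(\log\frac{kR}2+\gamma_E\Big).
\]
Here $\gamma_E$ is Euler's constant and
\[
\Psi_k(x)=-\frac1{2\pi}J_0(k|x|)\log\frac{|x|}R+\chi(k^2|x|^2),
\]
where $\chi$ is entire, real on $\R$, and $\chi(0)=0$.

Let $V_k:H^{-1/2}(\p\OO)\to H^{1/2}(\p\OO)$ be the operator with kernel $\Psi_k(x-y)$. It is an
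entire function of $k^2$, and $V_k-V_0$ is compact. Since $R$ exceeds the logarithmic capacity of
$\OO$, the operator $V_0$ is positive and invertible, see \cite[Chapter 8]{Mc}. Choose $k_0>0$ so
that $V_k$ and $\tilde V_k$ are positive and invertible for $0\le k\le k_0$.

We equip $S^1$ with the normalized arc length $d\sigma$ and define
\[
E_kf(x):=\int_{S^1}e^{ik\omega\cdot x}f(\omega)\,d\sigma(\omega),\qquad
E_k^\dagger\rho(\theta):=\int_{\p\OO}e^{-ik\theta\cdot x}\rho(x)\,ds(x).
\]
Both operators are entire in $k$, and they are adjoint to each other for real $k$. The kernel of
$E_kE_k^\dagger$ is $J_0(k|x-y|)$, so the Helmholtz single layer operator is
$V_k+\ell(k)E_kE_k^\dagger$. Whenever the inverse exists, set
\begin{equation}\label{eq:F}
F(k,z;\theta,\omega):=\int_{\p\OO}e^{-ik\theta\cdot x}\,
(V_k+zE_kE_k^\dagger)^{-1}(e^{ik\omega\cdot x})\,ds .
\end{equation}
Representing $u^s$ as a single layer potential, we obtain
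\begin{equation}\label{eq:echo}
u^\infty(k,\theta,\omega)=-\frac{e^{i\pi/4}}{\sqrt{8\pi k}}\,F(k,\ell(k);\theta,\omega)
\end{equation}
for all $k>0$ such that the right-hand side is defined.

For $0<k\le k_0$, the operator
\[
K=K(k):=E_k^\dagger V_k^{-1}E_k
\]
on $L^2(S^1)$ is nonnegative and has a smooth kernel. For $\kappa>0$, let $P_\kappa$ be the
orthogonal projection onto $\ker(K-\kappa)$. We use the same letter for an operator and its
continuous kernel. By Mercer's theorem, $\sum_\kappa\kappa|P_\kappa(\theta,\omega)|$ converges
uniformly. If $z\notin\R$, then $1+zK$ is invertible, hence so is $V_k+zE_kE_k^\dagger$, and $F$ is
the kernel of $K(1+zK)^{-1}$. Thus
\begin{equation}\label{eq:series}
F(k,z;\theta,\omega)=\sum_{\kappa>0}\frac{\kappa}{1+z\kappa}\,P_\kappa(\theta,\omega).
\end{equation}

\begin{lemma}\label{lem:residues}
If $\OO$ and $\tilde\OO$ have the same echo at $(\theta,\omega)$, then
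$P_\kappa(\theta,\omega)=\tilde P_\kappa(\theta,\omega)$ for all $0<k\le k_0$ and all $\kappa>0$.
\end{lemma}

\begin{proof}
Write $k=e^t$. Then $V_k+\ell(k)E_kE_k^\dagger$ is an entire function of $t$. It is a compact
perturbation of $V_0$, and it is invertible for real $t\le\log k_0$ because $\Im\ell(k)=1/4$. By the
analytic Fredholm theorem, $F(k,\ell(k);\theta,\omega)$ is meromorphic in $t\in\C$. By
(\ref{eq:echo}), this function is the same for the two obstacles.

Fix $0<k\le k_0$. Replacing $t$ by $t-2\pi im$ leaves $k$ unchanged and replaces $\ell(k)$ by
$z_m:=\ell(k)+im$. Therefore
\[
G(z):=F(k,z;\theta,\omega)-\tilde F(k,z;\theta,\omega)
\]
vanishes at $z_m$ for $m=0,1,2,\dots$. Since $|1+z\kappa|\ge\Im z/|z|$, formula (\ref{eq:series})
shows that $G(z)/z$ is bounded and holomorphic in the half-plane $\Im z>1/8$. Its zeros $z_m$ violate
the Blaschke condition, as
\[
\sum_{m}\frac{\Im z_m-1/8}{1+|z_m|^2}=\infty .
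\]
Hence $G=0$. The series (\ref{eq:series}) is meromorphic in $z\in\C$, and its residue at
$z=-1/\kappa$ is $P_\kappa(\theta,\omega)$.
\end{proof}

For $j=0,1,2,\dots$ define
\[
K_j:=\sum_{0<\kappa\le k^{2j-1}}\kappa P_\kappa .
\]
Note that $K_0=K$ for small $k$. If the echoes at $(\theta,\omega)$ agree, then Lemma
\ref{lem:residues} gives the following identity for the kernels of the powers of $K_j$:
\begin{equation}\label{eq:powers}
K_j^p(\theta,\omega)=\tilde K_j^p(\theta,\omega),\qquad j\ge0,\quad p\ge1,\quad 0<k\le k_0 .
\end{equation}

We now compute these kernels as $k\to0$. Let $e_m(\theta):=\theta^m$ for $m\in\mathbb Z$, and let
$\HH_j:=\linspan(e_j,e_{-j})$. Put $h_m(x):=x^m$ and $h_{-m}(x):=\bar x^m$ for $m\ge0$. By the
Jacobi--Anger expansion,
\[
E_ke_m=i^{|m|}J_{|m|}(k|x|)\,(x/|x|)^m=c_mk^{|m|}\big(h_m+O(k^2)\big),
\qquad c_m:=\frac{(i/2)^{|m|}}{|m|!},
\]
and $\|E_ke_m\|_{C^1(\p\OO)}\le C(Ck)^{|m|}$. Define
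\[
M_{mn}:=\int_{\p\OO}(V_0^{-1}h_n)\,\overline{h_m}\,ds,\qquad W_{mn}:=\overline{c_m}\,c_nM_{mn}.
\]
The kernel of $V_0$ is real and symmetric, so
\begin{equation}\label{eq:sym}
M_{mn}=\overline{M_{nm}}=\overline{M_{-m,-n}} .
\end{equation}
A nonzero harmonic polynomial does not vanish identically on $\p\OO$. Hence all finite principal
submatrices of $M$ and $W$ are positive definite. The entries $K_{mn}:=(Ke_n,e_m)$ satisfy
\begin{equation}\label{eq:entries}
K_{mn}=k^{|m|+|n|}W_{mn}(k),\qquad W_{mn}(k)=W_{mn}+O(k^2),\qquad
|W_{mn}(k)|\le C^{1+|m|+|n|}.
\end{equation}

Fix $j$, let $W_<:=(W_{mn})_{|m|,|n|<j}$, and define for $|n|\ge j$
\begin{align*}
Y^{(j)}_{mn}&:=\sum_{|q|<j}(W_<^{-1})_{mq}W_{qn}, && |m|<j,\\
W^{(j)}_{mn}&:=W_{mn}-\sum_{|q|<j}W_{mq}Y^{(j)}_{qn}, && |m|\ge j .
\end{align*}
Let $\Sigma_j:\HH_j\to\HH_j$ and $\Theta_j:\HH_{j+1}\to\HH_j$ be the corresponding blocks of the
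Schur complement $W^{(j)}$. Let $Y_j:\HH_j\to\HH_{j-1}$ be the corresponding block of $Y^{(j)}$,
with $Y_0:=0$. We extend these operators by zero to $L^2(S^1)$ and put
\[
B_j:=\Theta_j-\Sigma_jY_j^* .
\]

\begin{lemma}\label{lem:expansion}
Let $j\ge0$ and $p\ge1$. As $k\to0$,
\begin{equation}\label{eq:expansion}
K_j^p=k^{2jp}\Big(\Sigma_j^p+k\big(\Sigma_j^{p-1}B_j+B_j^*\Sigma_j^{p-1}\big)+O(k^2)\Big)
\end{equation}
in the supremum norm of kernels.
\end{lemma}

\begin{proof}
We first prove (\ref{eq:expansion}) in the operator norm for $p=1$. If $j=0$, it follows from
(\ref{eq:entries}). Let $j\ge1$, and let $\Pi$ be the orthogonal projection onto
$\linspan(e_m)_{|m|<j}$. Write $K$ in block form with respect to $\Pi$ and $1-\Pi$:
\[
K=\begin{pmatrix}A&AX\\X^*A&X^*AX+\Sigma\end{pmatrix}=K'+\Sigma,\qquad
K':=\begin{pmatrix}1\\X^*\end{pmatrix}A\begin{pmatrix}1&X\end{pmatrix}.
\]
By (\ref{eq:entries}), $A\ge ck^{2j-2}$ with $c>0$, so this formula defines $X$ and $\Sigma$. Their
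entries are $k^{|n|-|m|}Y^{(j)}_{mn}(k)$ and $k^{|m|+|n|}W^{(j)}_{mn}(k)$, where the argument $k$
means that $W$ is replaced by $W(k)$. Using (\ref{eq:entries}) again, we get
\[
X=kY_j+O(k^2),\qquad\Sigma=k^{2j}\big(\Sigma_j+k(\Theta_j+\Theta_j^*)+O(k^2)\big).
\]

The nonzero eigenvalues of $K'$ are the eigenvalues of $A^{1/2}(1+XX^*)A^{1/2}$, so they are at
least $ck^{2j-2}$. The null space of $K'$ consists of the vectors $(-Xf,f)$, and the orthogonal
projection onto it is
\[
Q=1-\Pi-X-X^*+O(k^2).
\]
Let $r:=ck^{2j-2}/2$. Since $\|\Sigma\|=O(k^{2j})$, for small $k$ every eigenvalue of $K$ is either
$O(k^{2j})$ or larger than $3r/2$. Therefore
\[
K_j=\frac1{2\pi i}\oint_{|\lambda|=r}\lambda\,(\lambda-K'-\Sigma)^{-1}\,d\lambda .
\]
Expand the resolvent in powers of $\Sigma$. The function $(\lambda-K')^{-1}-Q/\lambda$ is
holomorphic for $|\lambda|\le r$. Hence the term of order zero contributes nothing, and the term of
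order one contributes $Q\Sigma Q$. The remainder is $O(\|\Sigma\|^2/r)=O(k^{2j+2})$. Thus
\[
K_j=\Sigma-X\Sigma-\Sigma X^*+O(k^{2j+2})=k^{2j}\big(\Sigma_j+k(B_j+B_j^*)+O(k^2)\big).
\]
As $B_j\Sigma_j=0$, taking powers gives (\ref{eq:expansion}) in the operator norm for all $p$.

It remains to estimate the kernels. We have $0\le K_j^p\le Ck^{2j(p-1)}K$, and so
\[
|(K_j^p)_{mn}|\le Ck^{2j(p-1)}(K_{mm}K_{nn})^{1/2}\le Ck^{2j(p-1)}(Ck)^{|m|+|n|}.
\]
Hence the entries with $|m|+|n|\ge2j+2$ contribute $O(k^{2jp+2})$ to the kernel of $K_j^p$. The two
explicit terms in (\ref{eq:expansion}) have no such entries. The finitely many other entries are
controlled by the operator norm.
\end{proof}

We have no information on the $O(k^2)$ terms in (\ref{eq:entries}). The point of Lemma
\ref{lem:expansion} is that they do not enter the two leading coefficients, however large $j$ is.

\begin{lemma}\label{lem:comparison}
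Let $d\ge0$. Suppose that $\OO$ and $\tilde\OO$ have the same echo at $(\theta,\omega)$, and that
$M_{mn}=\tilde M_{mn}$ for $|m|+|n|<d$. Then
\begin{equation}\label{eq:comparison}
\sum_{\substack{|m|+|n|=d\\ ||m|-|n||\le1}}
\overline{c_m}\,c_n\,(\tilde M_{mn}-M_{mn})\,\theta^m\bar\omega^n=0 .
\end{equation}
In particular, equality of one echo implies $M_{00}=\tilde M_{00}$.
\end{lemma}

\begin{proof}
Let $j:=\lfloor d/2\rfloor$. If $|m|,|n|\ge j$ and $|m|+|n|\le d$, then $W^{(j)}_{mn}-W_{mn}$
involves only entries $W_{m'n'}$ with $|m'|+|n'|<d$. The same is true of $Y_j$. Hence
$\tilde Y_j=Y_j$, and $\tilde W^{(j)}_{mn}-W^{(j)}_{mn}=\tilde W_{mn}-W_{mn}$ for these $m$ and $n$.

We use (\ref{eq:powers}) and (\ref{eq:expansion}) with $p=1$. If $d=2j$, then the coefficient of
$k^{2j}$ gives (\ref{eq:comparison}). If $d=2j+1$, then $\tilde\Sigma_j=\Sigma_j$, so
$\tilde B_j-B_j=\tilde\Theta_j-\Theta_j$. In this case the coefficient of $k^{2j+1}$ gives
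(\ref{eq:comparison}).
\end{proof}

\section{Inverse problem with two echoes}

This section contains the proof of Theorem \ref{thm:connected}. The obstacles need not be connected
until the last step.

For a harmonic polynomial $h$, define
\[
u_h(x):=h(x)+\frac1{2\pi}\int_{\p\OO}\log\frac{|x-y|}R\,(V_0^{-1}h)(y)\,ds(y).
\]
This function is continuous in $\C$, harmonic in $\Omega$, and zero on $\OO$. Write
$u_n:=u_{h_n}$. Expanding the logarithm, we obtain for large $|x|$
\begin{equation}\label{eq:multipole}
u_n=h_n+\frac{M_{0n}}{2\pi}\log\frac{|x|}R
-\sum_{p\ge1}\frac{M_{-p,n}\,x^{-p}+M_{pn}\,\bar x^{-p}}{4\pi p}.
\end{equation}

\begin{lemma}\label{lem:harmonic}
Let $v$ be harmonic in $\Omega$ and tend to zero at $\p\OO$. Suppose that
$v=h+b\log(|x|/R)+o(1)$ at infinity, where $h$ is a harmonic polynomial and $b\in\C$. Then $v=u_h$.
\end{lemma}

\begin{proof}
As $M_{00}>0$, we can choose $b'$ so that $v-u_h-b'u_0$ has no logarithmic term. This function is
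bounded, harmonic and zero on the boundary, so it vanishes. Its limit at infinity is $-b'$. Hence
$b'=0$.
\end{proof}

\begin{theorem}\label{thm:conformal}
Let $\Phi:\Omega\to\tilde\Omega$ be a conformal bijection such that
\begin{equation}\label{eq:Phi}
\Phi(x)=x+\delta x^{1-d}+O(|x|^{-d}),\qquad x\to\infty,
\end{equation}
where $d\ge1$ and $\delta\in\C$. If $\OO$ and $\tilde\OO$ have the same echo at $(\theta,\omega)$,
then
\[
\Re\big(\delta\,\bar\xi^{\,d}\big)=0,\qquad\text{where }\xi:=\frac{\omega-\theta}{|\omega-\theta|}.
\]
Consequently, if the echoes agree on a set $\PP$ that is not dihedral, and there is a conformal
bijection $\Phi:\Omega\to\tilde\Omega$ with $\Phi(x)=x+O(1)$, then $\OO=\tilde\OO$.
\end{theorem}

\begin{proof}
Let $0\le n<d$. Substituting (\ref{eq:Phi}) into the expansion (\ref{eq:multipole}) of
$\tilde u_n$, we get
\begin{equation}\label{eq:composition}
\tilde u_n\circ\Phi=\tilde u_n+n\delta x^{n-d}+\frac{\tilde M_{0n}}{2\pi}\Re(\delta x^{-d})
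+O(|x|^{n-d-1}).
\end{equation}
The left-hand side is harmonic in $\Omega$ and tends to zero at $\p\OO$. By Lemma
\ref{lem:harmonic}, it equals $u_n$.

Put $D_{mn}:=\tilde M_{mn}-M_{mn}$ and compare coefficients in (\ref{eq:composition}). Using
(\ref{eq:sym}) for negative $n$, we find that $D_{mn}=0$ for $|m|+|n|<d$. We also find that
$D_{-d,0}=dM_{00}\delta$, and that
\[
D_{-p,n}=4\pi pn\,\delta,\qquad D_{pn}=0,\qquad\text{if }p,n\ge1,\ p+n=d .
\]
By (\ref{eq:sym}), the only entries that can contribute to (\ref{eq:comparison}) are therefore
\[
D_{-p,n}=\beta\delta,\qquad D_{p,-n}=\beta\bar\delta,\qquad p,n\ge0,\quad p+n=d,\quad|p-n|\le1 .
\]
Here $\beta=M_{00}$ if $d=1$, and $\beta=4\pi\lfloor d/2\rfloor\lceil d/2\rceil$ if $d\ge2$. In both
cases $\beta>0$.

Note that $\xi^2=-\theta\omega$. If $d=2j$, then (\ref{eq:comparison}) reads
\[
0=2\beta|c_j|^2\Re\big(\delta\,\bar\theta^j\bar\omega^j\big)
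=2(-1)^j\beta|c_j|^2\Re\big(\delta\,\bar\xi^{\,d}\big).
\]
If $d=2j+1$, then $\overline{c_j}\,c_{j+1}=i\eta$ with $\eta>0$, and (\ref{eq:comparison}) reads
\[
0=2i\eta\beta\Re\big(\delta\,\bar\theta^j\bar\omega^j(\bar\omega-\bar\theta)\big)
=2i(-1)^j\eta\beta\,|\omega-\theta|\Re\big(\delta\,\bar\xi^{\,d}\big).
\]
This proves the first claim.

For the second claim, suppose that $\Phi$ is not the identity. Then (\ref{eq:Phi}) holds with some
$d\geq1$ and $\delta\ne0$. By the first claim, all axes of $\PP$ lie in the zero set of
$x\mapsto\Re(\delta\bar x^d)$. This set consists of $d$ lines at angles $\pi/d$, so $\PP$ is
dihedral, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:connected}]
Let $\OO$ and $\tilde\OO$ be connected and have at least one echo in common. Set
$\Phi:=\tilde\psi\circ\psi^{-1}$, with $\psi$ and $\tilde\psi$ as in (\ref{eq:psi}). Then
$\Phi(x)=\lambda x+O(1)$, where $\lambda=\tilde\gamma/\gamma>0$. Lemma \ref{lem:harmonic} gives
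\[
\tilde u_0\circ\Phi=\Big(1+\frac{\tilde M_{00}}{2\pi}\log\lambda\Big)u_0 .
\]
By Lemma \ref{lem:comparison}, $\tilde M_{00}=M_{00}$. Comparing the logarithmic terms, we get
$\lambda=1$, that is,
\begin{equation}\label{eq:capacity}
\tilde\gamma=\gamma .
\end{equation}
The first claim now follows from Theorem \ref{thm:conformal}.

Suppose that $\PP$ is dihedral. After a rotation, its axes are among the lines $\R e^{i\pi l/d}$,
$l\in\mathbb Z$. Consider the two obstacles
\[
\OO_\pm:=\{re^{i\varphi}:0\le r\le1\pm\tfrac12\sin d\varphi\}.
\]
The reflection in any of these lines maps $\OO_+$ onto $\OO_-$. By Lemma \ref{lem:mirror}, they have
the same echoes on $\PP$.
\end{proof}

\section{Inverse problem for obstacles with several components}

We turn to Theorem \ref{thm:several}. Two multiply connected exteriors need not be conformally
equivalent. We show that they are equivalent if sufficiently many entries of $M$ and $\tilde M$
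agree. For the facts about algebraic curves used below, see \cite{GH}.

\begin{lemma}\label{lem:double}
Suppose that $\OO$ and $\tilde\OO$ have at most $N$ components each, and that
$M_{mn}=\tilde M_{mn}$ for $|m|+|n|\le22N^2$. Then there is a conformal bijection
$\Phi:\Omega\to\tilde\Omega$ with $\Phi(x)=x+O(1)$.
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the Schottky double of $\Omega\cup\{\infty\}$. It is a compact Riemann surface of
genus $g\le N-1$ with an antiholomorphic involution $\tau$. The complement of the fixed point set of
$\tau$ has two components, one of which is $\Omega\cup\{\infty\}$.

Let $h$ be a real harmonic polynomial of degree at most $N$. By Schwarz reflection, $u_h$ extends to
a $\tau$-odd harmonic function on $\mathcal X\setminus\{\infty,\tau\infty\}$. The $(1,0)$-part
$\p u_h$ of its differential is meromorphic on $\mathcal X$. Its only possible poles are $\infty$
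and $\tau\infty$, and they have order at most $N+1$. The differential $\p u_0$ has simple poles at
both points, and hence it has $2g$ zeros. Define
\[
f_h:=\p u_h/\p u_0 .
\]
Then $f_h\circ\tau=\overline{f_h}$, and $f_h=O(|x|^N)$ as $x\to\infty$. The poles of all the $f_h$ are
bounded by one divisor of degree $2g+2N<L$, where $L:=4N$. In particular:
\begin{itemize}
\item[(Z)] A polynomial of degree at most $L$ in the functions $f_h$ has at most $L^2$ poles. So it
is identically zero if it vanishes at $\infty$ to an order greater than $L^2$.
\end{itemize}

The real linear map $h\mapsto f_h$ is injective. Since $f_h\circ\tau=\overline{f_h}$, the complex
span of the $f_h$ has dimension $2N+1$. It contains the constants, and it defines a map from
$\mathcal X$ onto a curve in $\mathbb P^{2N}$ that lies in no hyperplane. Such a curve has degree at
least $2N$. The product of this degree and the degree of the map is at most $2g+2N<4N$. Hence the map
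has degree one, and the $f_h$ generate the function field of $\mathcal X$.

Let $f:=f_{\Re x}$. By (\ref{eq:multipole}), $f=2\pi x/M_{00}+O(1)$, so $f$ is not constant. There
are only finitely many fields between $\C(f)$ and the function field. Thus $f$ and $f_h$ generate the
function field for all $h$ outside finitely many proper subspaces. Fix an $h$ with this property for
both obstacles, and write $y:=f_h$ and $\tilde y:=\tilde f_h$. Let $\QQ$ be an irreducible polynomial
with $\QQ(f,y)=0$. Its degree is at most $L$.

Put $s:=21N^2$, so that $s+N\le22N^2$ and $s-NL>L^2$. By the hypothesis and (\ref{eq:multipole}),
$u_n-\tilde u_n=O(|x|^{-s-1})$ for $|n|\le N$. It follows that
\[
f-\tilde f=O(|x|^{N-s}),\qquad y-\tilde y=O(|x|^{N-s}).
\]
Therefore $\QQ(\tilde f,\tilde y)=O(|x|^{NL-s})$, and (Z) gives $\QQ(\tilde f,\tilde y)=0$. So both
$\mathcal X$ and $\tilde{\mathcal X}$ are normalizations of the curve $\QQ=0$, and there is a unique
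biholomorphic map $\Phi:\mathcal X\to\tilde{\mathcal X}$ with
\begin{equation}\label{eq:normalization}
(\tilde f,\tilde y)\circ\Phi=(f,y).
\end{equation}

We check the behaviour of $\Phi$ at $\infty$. The functions $f$ and $\tilde f$ have simple poles
there, so the equation $\tilde f\circ\phi=f$ defines a germ $\phi(x)=x+O(|x|^{N-s})$. Then
\[
\tilde y\circ\phi-y=O(|x|^{2N-s}),\qquad\QQ(f,\tilde y\circ\phi)=0=\QQ(f,y).
\]
Suppose that $\tilde y\circ\phi\not\equiv y$. Taylor's formula in the second variable then gives
$\p_2\QQ(f,y)=O(|x|^{NL-s})$. By (Z), $\p_2\QQ(f,y)=0$. This is impossible, since $\p_2\QQ$ is a
nonzero polynomial of lower degree than the irreducible polynomial $\QQ$. Hence $\phi$ satisfies
(\ref{eq:normalization}). As $(\tilde f,\tilde y)$ is injective outside a finite set, $\Phi=\phi$
near $\infty$.

Finally, $\tilde\tau\circ\Phi\circ\tau$ also satisfies (\ref{eq:normalization}), so it equals
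$\Phi$. Thus $\Phi$ maps the fixed point set of $\tau$ onto that of $\tilde\tau$. Since
$\Phi(\infty)=\infty$, it maps $\Omega$ onto $\tilde\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:several}]
By Lemma \ref{lem:residues}, the kernels of $K(k)$ and $\tilde K(k)$ agree on
$\Gamma_1\times\Gamma_2$ for small $k$. They are analytic at $k=0$. By (\ref{eq:entries}), the
coefficient of $k^p$ in their difference is a trigonometric polynomial of degree at most $p$ in each
variable. If $p\le22N^2$, then $2p+1\le45N^2$, so this polynomial vanishes identically. For
$|m|+|n|=p$, its coefficient of $\theta^m\bar\omega^n$ is $W_{mn}-\tilde W_{mn}$. Hence Lemma
\ref{lem:double} applies, and Theorem \ref{thm:conformal} gives $\OO=\tilde\OO$.
\end{proof}

\section{Inverse problem with one echo}

In this last section we use the higher powers in (\ref{eq:powers}) to prove Theorem \ref{thm:one}.

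Let $\OO$ and $\tilde\OO$ be connected and have the same echo at $(-1,1)$. By (\ref{eq:capacity}),
$\gamma=\tilde\gamma$. By Theorem \ref{thm:conformal} with $d=1$, $\Re a_0=\Re\tilde a_0$. We dilate
and translate both obstacles, and translate $\tilde\OO$ vertically, so that
\[
\gamma=\tilde\gamma=1,\qquad a_0=\tilde a_0=0 .
\]
This preserves the equality of the echoes and the coefficients $a_l$, $\tilde a_l$ with $l\ge1$.
Below, a rational function of some coefficients means a rational function of their real and
imaginary parts.

The Faber polynomials $F_n$ and the Grunsky coefficients $b_{mn}=b_{nm}$, $m,n\geq1$, satisfy
\[
F_m(\psi(w))=w^m+m\sum_{n\ge1}b_{mn}w^{-n},\qquad
\log\frac{\psi(w)-\psi(v)}{w-v}=-\sum_{m,n\ge1}b_{mn}w^{-m}v^{-n},
\]
see \cite[Chapter 4]{Du}. The polynomial $F_n-x^n$ has degree at most $n-2$, and its coefficients are
polynomials in $a_1,\dots,a_{n-1}$. Moreover, $b_{mn}-a_{m+n-1}$ is a polynomial in the $a_l$ with
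$l<m+n-1$.

Consider the inner product $\MM(h,h'):=\int_{\p\OO}(V_0^{-1}h)h'\,ds$ on real harmonic polynomials.
By Lemma \ref{lem:harmonic}, $u_{F_n}\circ\psi=w^n-\bar w^{-n}$. The density $V_0^{-1}h$ is the
exterior normal derivative of $u_h$. Hence $(V_0^{-1}F_n)\,ds=2ne^{int}\,dt$ at the point
$\psi(e^{it})$. It follows that $\Re F_n$ and $\Im F_n$ are $\MM$-orthogonal to the constants. The
block of the Gram matrix that pairs $(\Re F_m,\Im F_m)$ with $(\Re F_n,\Im F_n)$ is
\begin{equation}\label{eq:gram}
2\pi\big(n\,\delta_{mn}I+mn\,Z(b_{mn})\big),\qquad
Z(b):=\begin{pmatrix}\Re b&\Im b\\ \Im b&-\Re b\end{pmatrix},
\end{equation}
where $\delta_{mn}$ is the Kronecker symbol.

For $j\ge1$, take the Schur complement of this Gram matrix with respect to the polynomials of degree
less than $j$. Let $S_j$ and $T_j$ be its $(j,j)$ and $(j,j+1)$ blocks. Then
\begin{equation}\label{eq:ST}
\begin{aligned}
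S_j&=2\pi j^2Z(a_{2j-1})+(\text{a rational function of }a_1,\dots,a_{2j-2}),\\
T_j&=2\pi j(j+1)Z(a_{2j})+(\text{a rational function of }a_1,\dots,a_{2j-1}).
\end{aligned}
\end{equation}
The denominators are principal minors of the Gram matrix. Since $\tr Z(b)=0$, the trace of $S_{j+1}$
depends only on $a_1,\dots,a_{2j}$.

Replacing $F_j$ and $F_{j+1}$ by $x^j$ and $x^{j+1}$ does not change $S_j$ or $T_j$. So in the
orthonormal bases $(\sqrt2\Re e_n,\sqrt2\Im e_n)$ of the spaces $\HH_n$, $n\geq1$, we have
\[
\Sigma_j=2|c_j|^2S_j,\qquad\Theta_j=2\,\overline{c_j}\,c_{j+1}T_j .
\]
Also, $Y_j$ is $i$ times a real matrix that is rational in $a_1,\dots,a_{2j-2}$. Let
$\epsilon:=(1,0)^t$. Up to a nonzero imaginary factor depending only on $j$, the coordinate vector
of the function $B_j(\cdot,1)\in\HH_j$ is therefore
\begin{equation}\label{eq:v}
v_j=T_j\epsilon+S_jy_j,
\end{equation}
where $y_j\in\R^2$ is rational in $a_1,\dots,a_{2j-2}$.

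\begin{lemma}\label{lem:flip}
Let $j\geq1$ and $J:=\operatorname{diag}(1,-1)$. If $(S_j)_{12}\ne0$, then $(\tilde S_j,\tilde v_j)$
equals either $(S_j,v_j)$ or $(JS_jJ,Jv_j)$.
\end{lemma}

\begin{proof}
We evaluate (\ref{eq:expansion}) at $(-1,1)$. The first term is a nonzero multiple of
$(S_j^p)_{11}$. The kernel of $\Sigma_j^{p-1}B_j$ is purely imaginary. It has parity $(-1)^j$ in the
first variable and $(-1)^{j+1}$ in the second. Hence this kernel and its adjoint have the same value
at $(-1,1)$, and the second term is a nonzero multiple of $\epsilon^tS_j^{p-1}v_j$. The factors
depend only on $j$ and $p$. By (\ref{eq:powers}), both numbers are the same for the two obstacles.

The numbers $(S_j^p)_{11}$, $p=1,2,3$, determine in turn $(S_j)_{11}$, $(S_j)_{12}^2$ and
$(S_j)_{22}$. The numbers $\epsilon^tS_j^{p-1}v_j$, $p=1,2$, then determine the first component of
$v_j$, and the product of its second component with $(S_j)_{12}$.
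\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Our first condition on $\OO$ is
\begin{itemize}
\item[(A1)] $(S_j)_{12}\ne0$ for all $j\ge1$.
\end{itemize}
By (\ref{eq:ST}), none of these rational functions is identically zero. Assume (A1). Lemma
\ref{lem:flip} gives
\begin{equation}\label{eq:trace}
\tr\tilde S_j=\tr S_j,\qquad j\ge1 .
\end{equation}
Reflecting $\tilde\OO$ in the real axis replaces $\tilde S_1$ by $J\tilde S_1J$ and preserves the
echo. So we may assume that $\tilde S_1=S_1$.

Suppose that $\tilde a_l=a_l$ for $l\le2j-2$. If the first alternative of Lemma \ref{lem:flip} holds,
as it does for $j=1$, then (\ref{eq:ST}) and (\ref{eq:v}) give $\tilde a_{2j-1}=a_{2j-1}$ and
$\tilde a_{2j}=a_{2j}$.

Suppose that $j\ge2$ and the second alternative holds. The same formulas then express
$\tilde a_{2j-1}$ and $\tilde a_{2j}$ as rational functions $a^*_{2j-1}$ and $a^*_{2j}$ of
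$a_1,\dots,a_{2j}$. By (\ref{eq:trace}), the rational function
\[
r_j:=\tr S_{j+1}(a_1,\dots,a_{2j-2},a^*_{2j-1},a^*_{2j})-\tr S_{j+1}(a_1,\dots,a_{2j})
\]
is regular and vanishes at the coefficients of $\OO$. This is excluded by our second condition:
\begin{itemize}
\item[(A2)] For each $j\ge2$, the numerator of $r_j$ does not vanish at the coefficients of $\OO$.
\end{itemize}
Under (A1) and (A2), induction on $j$ gives $\tilde\psi=\psi$, and hence $\tilde\OO=\OO$.

It remains to show that $r_j$ is not identically zero. We evaluate it at the ellipse
$\psi(w)=w+a/w$, where $|a|<1$ and $\Im a^j\ne0$. In this case $b_{mn}=\delta_{mn}a^n/n$. By
(\ref{eq:gram}), $S_j=2\pi j(I+Z(a^j))$ and $\tr S_{j+1}=4\pi(j+1)$. As $JZ(b)J=Z(\bar b)$, we obtain
\[
a^*_{2j-1}=(\bar a^j-a^j)/j\ne0 .
\]
For the modified coefficients, the Gram matrix of the polynomials of degree at most $j$ is still
block diagonal and positive definite. However, now $b_{j-1,j+1}=a^*_{2j-1}\ne0$. So $S_{j+1}$ is
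obtained from a matrix of trace $4\pi(j+1)$ by subtracting a nonzero positive semidefinite matrix.
Hence $r_j<0$ at this point. The numerators of the functions $(S_j)_{12}$ and $r_j$ form the required
family of polynomials.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:mirror}]
The operator inverted in (\ref{eq:F}) has a symmetric kernel. By (\ref{eq:echo}) and analyticity in
$k$, this gives the reciprocity relation $u^\infty(k,\theta,\omega)=u^\infty(k,-\omega,-\theta)$. The
reflection in the axis is $\varrho(x)=-\theta\omega\bar x$. It satisfies $\varrho(\theta)=-\omega$
and $\varrho(\omega)=-\theta$. Therefore
\[
u^\infty_{\varrho(\OO)}(k,\theta,\omega)=u^\infty_{\OO}(k,\varrho(\theta),\varrho(\omega))
=u^\infty_{\OO}(k,-\omega,-\theta)=u^\infty_{\OO}(k,\theta,\omega).
\]
By (\ref{eq:F}), translation of the obstacle by $y$ multiplies the echo by
$e^{ik(\omega-\theta)\cdot y}$. This factor is $1$ when $y$ is orthogonal to the axis.
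\end{proof}

\begin{thebibliography}{99}

\bibitem{AQ} M. L. Agranovsky and E. T. Quinto, Injectivity sets for the Radon transform over
circles and complete systems of radial functions, \emph{J. Funct. Anal.} 139 (1996).

\bibitem{Bel} S. R. Bell, Finitely generated function fields and complexity in potential theory in
the plane, \emph{Duke Math. J.} 98 (1999).

\bibitem{CKL} D. Choi, J. Kim and M. Lim, Analytical shape recovery of a conductivity inclusion
based on Faber polynomials, \emph{Math. Ann.} 381 (2021).

\bibitem{Ch} T. J. Christiansen, Inverse obstacle problems with backscattering or generalized
backscattering data in one or two directions, \emph{Asymptot. Anal.} 81 (2013).

\bibitem{CH} T. J. Christiansen and P. D. Hislop, Some remarks on resonances in even-dimensional
Euclidean scattering, \emph{Trans. Amer. Math. Soc.} 368 (2016), arXiv:1307.5822.

\bibitem{CKl} D. Colton and R. Kleinman, The direct and inverse scattering problems for an arbitrary
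cylinder: Dirichlet boundary conditions, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 86 (1980).

\bibitem{CK} D. Colton and R. Kress, \emph{Inverse Acoustic and Electromagnetic Scattering Theory},
4th edition, Springer, 2019.

\bibitem{CS} D. Colton and B. D. Sleeman, Uniqueness theorems for the inverse problem of acoustic
scattering, \emph{IMA J. Appl. Math.} 31 (1983).

\bibitem{Du} P. L. Duren, \emph{Univalent Functions}, Springer, 1983.

\bibitem{Ga} R. J. Gardner, \emph{Geometric Tomography}, 2nd edition, Cambridge University Press,
2006.

\bibitem{GH} P. Griffiths and J. Harris, \emph{Principles of Algebraic Geometry}, Wiley, 1978.

\bibitem{HKS} H. Haddar, S. Kusiak and J. Sylvester, The convex back-scattering support,
\emph{SIAM J. Appl. Math.} 66 (2005).

\bibitem{KR} R. Kress and W. Rundell, Inverse obstacle scattering using reduced data,
\emph{SIAM J. Appl. Math.} 59 (1998).

\bibitem{LO} M. Lassas and L. Oksanen, An inverse problem for a wave equation with sources and
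observations on disjoint sets, \emph{Inverse Problems} 26 (2010), arXiv:1001.4940.

\bibitem{LL} J. Li and X. Liu, Inverse obstacle scattering from multi-frequency near-field
backscattering data, arXiv:2604.09642 (2026).

\bibitem{Ma} A. Majda, High frequency asymptotics for the scattering matrix and the inverse problem
of acoustical scattering, \emph{Comm. Pure Appl. Math.} 29 (1976).

\bibitem{Mc} W. McLean, \emph{Strongly Elliptic Systems and Boundary Integral Equations}, Cambridge
University Press, 2000.

\end{thebibliography}

\end{document}
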